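# Optimal Approximation Ratios in Sliding Windows: Matching, Vertex Cover and Interval Selection

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic semi-streaming algorithm that maintains a $(2+\varepsilon)$-approximate maximum-weight matching of the last $L$ edges of a stream. The best previous ratio, even for unweighted graphs, was $3+\varepsilon$, and whether $2.99$ is achievable was an explicit open question. The same method gives ratio $2+\varepsilon$ for vertex cover and for maximum coverage. A second method improves sliding-window interval selection from $11/3+\varepsilon$ to $5/2+\varepsilon$. By known lower bounds, the constants for matching, vertex cover and interval selection are optimal.

## 1. Introduction

In the sliding-window model, items arrive at times $1,2,\dots$. At time $T$ the algorithm must output a solution for the *window*, which consists of the items at positions $\max(1,T-L+1),\dots,T$.

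Approximation ratios are written as numbers at least $1$. A word holds a vertex name, weight, coordinate or age. *Semi-streaming* space is $n\,\mathrm{polylog}\,n$ bits for an $n$-vertex graph, where weights and $L$ are polynomially bounded. We write $[m]=\{1,\dots,m\}$ and assume $0<\varepsilon\le 1/2$.

### Previous results

**Matching.** Crouch, McGregor and Stubbs [10] gave a semi-streaming $(3+\varepsilon)$-approximation for unweighted matching in 2013. For weighted matching, Biabani, de Berg and Monemizadeh [5] obtained $3.5+\varepsilon$. Alexandru, Dvořák, Konrad and Naidu [1] improved this to $3+\varepsilon$. They also obtained $2+\varepsilon$, but in $\tilde O(\sqrt{nL})$ space. They asked two questions:

- Is there a semi-streaming $2.99$-approximation for unweighted matching in sliding windows?
- Can one prove a stronger inapproximability bound for sliding windows than for insertion-only streams?

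Assadi, Jiang and Xiang [3] recently proved that no single-pass semi-streaming algorithm, even a randomized one, achieves a constant ratio below $2$ for bipartite matching or bipartite vertex cover. These bounds carry over to sliding windows by taking $L$ to be the stream length. This left the optimal ratio between $2$ and $3$.

**Vertex cover and coverage.** For vertex cover, the ratio $4+\varepsilon$ of Krauthgamer and Reitblat [15] was improved to $3+\varepsilon$ in [18] (see [2]). Epasto, Lattanzi, Vassilvitskii and Zadimoghaddam [12] obtained $3+\varepsilon$ for maximizing a monotone submodular function over $k$-element sets. I know of no better ratio in comparable space for coverage functions given by a value oracle.

**Interval selection.** The task is to find a largest family of disjoint intervals. Emek, Halldórsson and Rosén [11] showed that the optimal ratio in insertion-only streams is $2$. For sliding windows, Alexandru and Konrad [2] obtained $11/3+\varepsilon$ in space near-linear in the optimum. They also showed that every ratio below $5/2$ requires $\Omega(L)$ bits.

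### New results

All four algorithms are deterministic and are correct at every time step.

**Theorem 1.** For general graphs with edge weights in $[W]$, a $(2+\varepsilon)$-approximate maximum-weight matching of the window can be maintained in $2^{O(1/\varepsilon)}\,\nu\log^2(2W)$ words. Here $\nu$ is the largest cardinality of a matching in the current window. For hypergraphs whose edges have at most $r$ vertices, with $r\ge2$ fixed, the same holds with ratio $r+\varepsilon$.

**Theorem 2.** A $(2+\varepsilon)$-approximate minimum vertex cover of the window can be maintained in $2^{O(1/\varepsilon)}\,\nu$ words.

**Theorem 3.** Suppose the optimum of maximum $k$-coverage lies in $[1,\Lambda]$ in every window. A $(2+\varepsilon)$-approximation can be maintained while storing $2^{O(1/\varepsilon)}\,k\log(2\Lambda)$ items and making value queries only on stored items.

**Theorem 4.** For intervals with endpoints in $[U]$, $U\ge2$, a $(5/2+\varepsilon)$-approximate interval selection can be maintained in $\alpha\cdot(\varepsilon^{-1}\log U)^{O(1/\varepsilon)}$ words. Here $\alpha$ is the optimum of the current window.

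Theorem 1 answers the first question of [1] positively. Together with [3], it shows that the optimal ratio is the same in the two models. Taking $\varepsilon=1/\log\log n$ in Theorems 1 and 2 gives ratio $2+o(1)$ in semi-streaming space.

The price is an exponential dependence on $1/\varepsilon$, with large constants. In Theorem 4 the space also depends on the bit length of the coordinates.

### The idea

The key idea of [11] is to separate what an algorithm may output from what it remembers. Besides actual intervals, that algorithm keeps *virtual* ones, built from intervals that may since have been discarded. They cannot be output, but they ensure that every input leaves a *trace*, and the traces bound the optimum.

We apply this principle to expiration. As in the smooth histograms of Braverman and Ostrovsky [6], we run an insertion-only algorithm from many starting positions. A run that starts before the window has seen every item in it, but its solution may be invalid. A run that starts inside the window has a valid solution, but may have missed items. We use the traces of runs of the first kind to certify the solutions of runs of the second kind.

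Smooth histograms delete a run when its neighbours have nearly the same *value*. We delete a run when an *average of the traces* to its left is close to an average of the traces to its right. Individual traces may all be far apart, but such a pair of averages always exists.

## 2. A general sliding-window lemma

**Lemma 5.** Let $v_1,\dots,v_{3D}$ be vectors in a real inner-product space with $\|v_j\|^2\le B$. There is an index $i\in\{D+1,\dots,2D\}$ such that
$$\Big\|\sum_{d=1}^{D}\frac{v_{i-d}-v_{i+d}}{d}\Big\|\le 15\sqrt B .$$

This is the classical boundedness of the discrete Hilbert transform. It is closely related to the margin bound for threshold functions in [13].

*Proof.* We first show that $\big|\sum_{d=1}^D \sin(d\theta)/d\big|\le 1+\pi$ for all $\theta$. By symmetry, assume $0<\theta\le\pi$.

- The terms with $d\le 1/\theta$ contribute at most $1$, since $|\sin d\theta|\le d\theta$.
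- Any sum of consecutive values $\sin(d\theta)$ has modulus at most $1/\sin(\theta/2)\le\pi/\theta$. By summation by parts, the terms with $d>1/\theta$ contribute at most $\theta\cdot\pi/\theta=\pi$.

Put $v_j=0$ for $j\notin[3D]$. For $i\in\mathbb Z$, let $u_i$ be the sum in the statement. In each coordinate of an orthonormal basis of the span, the map $v\mapsto u$ is a convolution. Its Fourier multiplier has modulus $2\big|\sum_d\sin(d\theta)/d\big|$. Parseval's identity gives
$$\sum_i\|u_i\|^2\le 4(1+\pi)^2\cdot 3DB\le 225\,DB .$$
So one of the $D$ permitted indices has $\|u_i\|^2\le225B$. ∎

Fix a deterministic insertion-only algorithm. *Run $j$* is its execution on the items at positions $j,j+1,\dots$. Suppose the state of run $j$ at time $t\ge j$ determines a vector $\phi_j(t)$, its *trace*. Suppose also that there are a constant $c\ge1$ and a positive function $F(j,t)$, nonincreasing in $j$, such that
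$$F(j,t)/c\ \le\ \|\phi_j(t)\|^2\ \le\ c\,F(j,t). \tag{1}$$
The algorithm needs inner products of traces. It does not need to know $F$.

For $0<\gamma<1$, set
$$D=\Big\lceil \exp\big(15\sqrt{2c^3}/\gamma\big)\Big\rceil,\qquad H_D=\sum_{d=1}^D\frac1d,\qquad \lambda_d=\frac1{dH_D}.$$

A **bridge built at time $t$** consists of $D$ *left runs* $a_1,\dots,a_D$ and $D$ *right runs* $b_1,\dots,b_D$, where
$$a_D<\dots<a_1<b_1<\dots<b_D\le t .$$
For a quantity $X_j$ attached to runs, write $\mathbb E^-X=\sum_d\lambda_dX_{a_d}$ and $\mathbb E^+X=\sum_d\lambda_dX_{b_d}$. Both are convex combinations. A bridge must satisfy
$$\|\mathbb E^-\phi(t)-\mathbb E^+\phi(t)\|\le\gamma\sqrt{F(b_1,t)}, \tag{2}$$
$$\|\phi_j(t)\|^2\le 2c^3F(b_1,t)\quad\text{for each of its runs } j. \tag{3}$$
The bridge *spans* the positions $s$ with $a_1<s<b_1$. Its runs keep processing items after time $t$, but (2) and (3) refer only to time $t$.

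**Lemma 6.** One can maintain *checkpoints* $s_1<\dots<s_N$ in the window, each holding its own run and at most one bridge, with the following properties at every time $T$.

- **(a)** The bridge of checkpoint $s_i$, if any, has $b_1=s_i$. Every window position is a checkpoint or is spanned by the bridge of the next checkpoint.
- **(b)** $F(s_{i+3D-1},T)<F(s_i,T)/2$ whenever $i+3D-1\le N$.

*Proof.* When item $T$ arrives, append checkpoint $T$ with a new run. Feed the item to every stored run, including those in bridges. Delete any checkpoint that has left the window, together with its bridge. These steps preserve (a).

Call a block of $3D$ consecutive checkpoints *flat* if the squared norms of their current traces are within a factor $2c^2$ of one another. While a flat block exists, do the following.

1. Apply Lemma 5 to its traces, obtaining a checkpoint $s_i$ in its middle third.
2. Form a bridge from copies of the runs $a_d=s_{i-d}$ and $b_d=s_{i+d}$, for $d\in[D]$.
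3. Give this bridge to $s_{i+1}$, replacing its old one. Delete $s_i$ and its bridge.

By flatness and (1), every squared norm in the block is at most $2c^3F(s_{i+1},T)$. This is (3). Lemma 5 and $H_D\ge\ln D$ then give (2). The new bridge spans all positions between $s_{i-1}$ and $s_{i+1}$, so (a) is preserved.

Each iteration deletes a checkpoint, so the loop ends. Afterwards no block is flat. For any block $s_i,\dots,s_{i+3D-1}$, taking the maximum and minimum over its runs,
$$cF(s_i,T)\ \ge\ \max\|\phi(T)\|^2\ >\ 2c^2\min\|\phi(T)\|^2\ \ge\ 2c\,F(s_{i+3D-1},T).$$
This is (b). ∎

Bridges are always built from exact runs, never from earlier bridges. Errors therefore do not accumulate.

## 3. Matching: proof of Theorem 1

We treat hyperedges with at most $r$ vertices. Graphs are the case $r=2$.

### The insertion-only algorithm

We use the algorithm of Paz and Schwartzman [16], with the analysis of Ghaffari and Wajc [14]. It keeps a stack of edges and an integer $y_v$ for each vertex, initially $0$. Write $y(e)=\sum_{v\in e}y_v$.

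If an arriving edge $e$ has $w_e>(1+\gamma)y(e)$, push it and add $g_e=w_e-y(e)$ to $y_v$ for every $v\in e$. Otherwise ignore it. The output $M$ is the greedy matching on the stack, scanned from newest to oldest. We need three facts.

**(M1)** Each $y_v$ is nondecreasing, and every edge seen so far satisfies $y(e)\ge w_e/(1+\gamma)$. This is immediate from the rule.

**(M2)** $w(M)\ge\|y\|_1/r$. The weight of a pushed edge $e$ is at least $g_e$ plus the gains $g_{e'}$ of all earlier pushed edges $e'$ that meet it. Every pushed edge belongs to $M$ or meets a later edge of $M$. Hence $w(M)\ge\sum_e g_e\ge\|y\|_1/r$.

**(M3)** If the largest matching among the edges seen has $\nu'$ edges, the run uses $O(\nu'\gamma^{-1}\log 2W)$ words. A push at $v$ leaves $y_v$ in $[1,W]$ and multiplies it by at least $1+\gamma$. So the stack has maximum degree at most $1+\log_{1+\gamma}W$. All stack edges meet the at most $r\nu'$ vertices of a maximal matching. Only nonzero values $y_v$ are stored.

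### The sliding-window algorithm

The trace of a run is the indicator vector of the set
$$\{(v,i):1\le i\le y_v\}.$$
Thus $\|\phi\|^2=\|y\|_1$. Let $F(j,t)$ be the maximum weight of a matching among positions $j,\dots,t$. By (M1) and (M2), $F/2\le\|y\|_1\le rF$, so (1) holds with $c=r$.

Apply Lemma 6, storing only the right runs of each bridge. Every stored run then starts inside the window. Output the heaviest of their matchings, and call its weight $\mathrm{ALG}$.

### Approximation ratio

Let the window be $[s,T]$, and let $O$ be an optimal matching of it, of weight $\mathrm{OPT}$. If $s$ is a checkpoint, (M1) and (M2) give $\mathrm{OPT}\le r(1+\gamma)\mathrm{ALG}$.

Otherwise $s$ is spanned by a bridge built at some time $t$ with $s<t\le T$. Split $O$ into the edges $O_1$ that arrived by time $t$ and the remaining edges $O_2$. For $q=1,2$, let $\chi_q$ be the indicator vector of
$$\bigcup_{e\in O_q} e\times[w_e].$$
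Because $O$ is a matching, $\chi_1+\chi_2$ is a $0/1$ vector and $\|\chi_1\|^2\le r\,\mathrm{OPT}$.

If a run has seen all edges of $O_q$, then by (M1) its trace satisfies
$$\langle\chi_q,\phi\rangle=\sum_{e\in O_q}\sum_{v\in e}\min(y_v,w_e)\ \ge\ \sum_{e\in O_q}\min(y(e),w_e)\ \ge\ \frac{w(O_q)}{1+\gamma}. \tag{4}$$

Every left run starts before $s$, so it has seen $O_1$ by time $t$. Also $F(b_1,t)\le\mathrm{OPT}$. Traces only grow coordinatewise, so (2), Cauchy–Schwarz and (4) give
$$\langle\chi_1,\mathbb E^+\phi(T)\rangle\ \ge\ \langle\chi_1,\mathbb E^+\phi(t)\rangle\ \ge\ \frac{w(O_1)}{1+\gamma}-\gamma\sqrt r\,\mathrm{OPT}.$$
This inequality accounts for the edges that the right runs never saw.

Every right run starts by time $t$, so it has seen $O_2$ by time $T$. By (4),
$$\langle\chi_2,\mathbb E^+\phi(T)\rangle\ge\frac{w(O_2)}{1+\gamma}.$$
Adding the two inequalities and using (M2),
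$$r\cdot\mathrm{ALG}\ \ge\ \mathbb E^+\|y(T)\|_1\ \ge\ \langle\chi_1+\chi_2,\mathbb E^+\phi(T)\rangle\ \ge\ (1-\gamma-\gamma\sqrt r)\,\mathrm{OPT}.$$
Taking $\gamma$ to be a sufficiently small constant multiple of $\varepsilon$ gives ratio $r+\varepsilon$, with $D=2^{O(1/\varepsilon)}$.

### Space

Checkpoint $s_i$ holds at most $D+1$ runs, all starting at or after $s_i$. For each of them, (M3) applies with $\nu'\le\min(\nu,F(s_i,T))$. Since $F(s_1,T)\le\nu W$, Lemma 6(b) gives
$$\sum_i\min(\nu,F(s_i,T))=O(D\nu\log2W).$$
The total is $O(D^2\gamma^{-1}\nu\log^22W)$ words. ∎

## 4. Vertex cover and coverage

### Proof of Theorem 2

Here the roles are reversed: a left run supplies the solution, and the right runs certify it.

Each run keeps a greedy maximal matching. Let $C_j(t)$ be its set of matched vertices. The trace has two components,
$$\phi_j(t)=\big(\mathbf 1_{C_j(t)},\ \mathbf 1_{[\,|C_j(t)|\,]}\big).$$
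Let $F(j,t)$ be the matching number of positions $j,\dots,t$. Then $2F\le\|\phi\|^2\le4F$, so (1) holds with $c=4$. Apply Lemma 6 with $\gamma=\varepsilon/10$, storing only the left runs of each bridge.

Let the window be $[s,T]$. If $s$ is a checkpoint, output $C_s(T)$, which is a $2$-approximation. Otherwise take the bridge spanning $s$, built at time $t$, and output the smallest $C_j(T)$ among its left runs. This set covers the window, because those runs start before $s$.

Let $Z$ be a minimum vertex cover of the window and let $\tau=|Z|$. Then $F(b_1,t)\le\tau$. By (3), each run of the bridge has $|C(t)|\le64\tau$. Test (2) against $(\mathbf 1_Z,0)$ and against $(0,\mathbf 1_{[64\tau]})$. This gives
$$\mathbb E^-|Z\cap C(t)|\ge\mathbb E^+|Z\cap C(t)|-\gamma\tau,\qquad \mathbb E^+|C(t)|\ge\mathbb E^-|C(t)|-8\gamma\tau .$$

The matching of a right run lies in the window, so for right runs
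$$|Z\cap C(t)|\ge\tfrac12|C(t)|.$$
The edges that a left run adds after time $t$ lie in the window and avoid $C(t)$. So for left runs
$$|Z\setminus C(t)|\ge\tfrac12\big(|C(T)|-|C(t)|\big).$$
Combining these inequalities,
$$\tau=\mathbb E^-|Z\cap C(t)|+\mathbb E^-|Z\setminus C(t)|\ \ge\ \tfrac12\mathbb E^-|C(T)|-5\gamma\tau .$$
The output therefore has at most $(2+\varepsilon)\tau$ vertices.

For the space bound, consider a left run held by checkpoint $s_i$, in a bridge built at time $t$. By (3), it had at most $64F(s_i,t)$ vertices at that time. It has since gained at most $2F(s_i,T)$ more. By Lemma 6(b), the total space is $O\big(D\sum_iF(s_i,T)\big)=O(D^2\nu)$. ∎

### Proof of Theorem 3

Items are sets in a space with measure $\mu$, and $f(S)=\mu(\bigcup S)$. We must choose at most $k$ items from the window.

Fix a guess $\Gamma>0$. Following Badanidiyuru et al. [4], a run adds an item to its solution $S$ if the item's marginal value is at least $\Gamma/(2k)$. Once $f(S)\ge\Gamma/2$, the run is *full* and stops. This happens after at most $k$ additions.

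Put $C=\bigcup S$ for a run that is not full, and $C=\emptyset$ for a full run. Use the trace
$$\phi=\big(\sqrt\Gamma,\ \sqrt\Gamma\cdot\mathbf 1[\text{full}],\ \mathbf 1_C\big)\in\mathbb R^2\oplus L^2(\mu).$$
Then (1) holds with $F\equiv\Gamma$ and $c=2$. Inner products can be computed from value queries, because
$$\mu\big(\textstyle\bigcup S\cap\bigcup S'\big)=f(S)+f(S')-f(S\cup S').$$

Apply Lemma 6 with $\gamma=\varepsilon/11$, storing only right runs. By (b) there are fewer than $3D$ checkpoints, so $O(D^2k)$ items are stored.

**Claim.** If $(1+4\gamma)\Gamma\le\mathrm{OPT}\le2\Gamma$, some stored run is full.

Suppose not. If the window start is a checkpoint, its run gives $\mathrm{OPT}\le f(S)+k\cdot\Gamma/(2k)<\Gamma$, a contradiction.

Otherwise take the bridge spanning the window start, built at time $t$. Split an optimal solution into $O_1$ and $O_2$ at time $t$, as in Section 3. Let $X=\bigcup O_1$, so $\mu(X)\le2\Gamma$.

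No right run was full at time $t$. By the second coordinate of (2), the left runs that were full at time $t$ have total weight at most $\gamma$. Every other left run satisfies $\mu(X\setminus C(t))\le|O_1|\Gamma/(2k)$. Testing (2) against $\mathbf 1_X$ gives
$$\mathbb E^+\mu(X\setminus C(t))\le\frac{|O_1|\Gamma}{2k}+2\gamma\Gamma+\sqrt2\,\gamma\Gamma .$$
Every right run has seen $O_2$ and is not full. Therefore
$$\mathrm{OPT}\le\mathbb E^+\Big[f(S(T))+\mu(X\setminus C(t))+\frac{|O_2|\Gamma}{2k}\Big]<(1+4\gamma)\Gamma .$$
This contradiction proves the claim.

Run this structure for every power $\Gamma$ of $1+\gamma$ in $[1/2,\Lambda]$, and output the best stored solution. The largest guess with $(1+4\gamma)\Gamma\le\mathrm{OPT}$ satisfies the hypothesis of the claim. It gives ratio at most $2(1+\gamma)(1+4\gamma)\le2+\varepsilon$. ∎

## 5. Interval selection: proof of Theorem 4

We view intervals as sets of consecutive integers in $[U]$. A set of points *pierces* a family if it meets every member. Let $\alpha(s,t)$ be the optimum for positions $s,\dots,t$.

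In this section the trace of a part of the stream is a set of points that pierces it. We will arrange that an initial part of the window has a trace almost as small as a stored, unexpired solution.

### 5.1 The insertion-only algorithm

The following is the result of [11], essentially in the simplified form of Cabello and Pérez-Lantero [7].

**Lemma 7.** On a nonempty insertion-only stream, one can maintain, for some $k$, a family of $k$ disjoint input intervals and a set of at most $2k-1$ points piercing the input. The space is $O(k)$ words, and $k$ grows by at most one per arrival.

*Proof.* Partition $[U]$ into $k$ consecutive regions. For each boundary between regions, keep a *cut point*, which is one of the two integers adjacent to that boundary. Each region stores input intervals $A$ and $B$ contained in it, such that $K=A\cap B=[\min B,\max A]$ is nonempty. The invariant is that every input interval contains a cut point or contains the set $K$ of some region.

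The first interval $I$ creates a single region with $A=B=I$. A later interval that crosses a boundary contains a cut point and is ignored. If $I$ lies inside a region, there are three cases.

- If $I$ meets $K$, replace $A$ by $I$ if $I$ ends earlier, and replace $B$ by $I$ if $I$ starts later. Then $K$ becomes $K\cap I$.
- If $I$ lies to the right of $K$, split the region just after $\max K$, and make $\max K$ a cut point. The left part stores $(A,A)$ and the right part stores $(I,I)$. Every interval containing the old $K$ contains the new cut point.
- The case where $I$ lies to the left of $K$ is symmetric.

Output one stored interval per region. The $k-1$ cut points, together with one point from each $K$, pierce the input. ∎

### 5.2 Anchors

An **anchor** is a triple $(M,Y,t)$, where $M$ is a family of disjoint input intervals, $Y\subseteq[U]$, and $t$ is a time. Its *slack* is $|Y|-|M|$. It *serves* a position $s\le t+1$ if both of the following hold:

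- all of $M$ arrived during $[s,t]$;
- $Y$ pierces every interval that arrived during $[s,t]$.

The *gaps* of the anchor are the maximal intervals of $[U]\setminus Y$. From time $t+1$ on, the anchor runs Lemma 7 separately in each gap, on the arriving intervals contained in that gap. Restarting inside previously found regions is an idea of [2]. The new ingredient is small slack.

**Lemma 8.** Suppose an anchor $(M,Y,t)$ serves $s$, and let $T\ge t$. Let $z$ be the optimum among the intervals that it stores at time $T$, all of which arrived during $[s,T]$. Then
$$\alpha(s,T)\le\tfrac52z+|Y|-|M|.$$

*Proof.* Suppose that $a$ gaps have received an interval, and that their runs hold solutions of total size $k$. Every interval from $[s,T]$ either contains a point of $Y$ or was given to one of these runs. By Lemma 7,
$$\alpha(s,T)\le|Y|+2k-a.$$

Clearly $z\ge|M|$ and $z\ge k$. Each member of $M$ contains a point of $Y$. So a member that meets a gap contains one of the two points bounding that gap, and each gap meets at most two members of $M$. Hence also $z\ge k+|M|-2a$. Finally,
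$$|M|+2k-a=\tfrac12|M|+\tfrac32k+\tfrac12(k+|M|-2a)\le\tfrac52z .\qquad∎$$

### 5.3 Nearly tight traces

Fix a real $\delta>0$ and an integer $h\ge2$. Put $\eta=1/(2h)$ and $P=\lceil4h^3\ln U\rceil$. The next lemma uses multiplicative weights for packing [17], with successive parts of the stream playing the role of iterations.

**Lemma 9.** For each *level* $\ell\in[h]$, there is a procedure that cuts the stream into consecutive *phases* and groups every $P$ phases into an *epoch*. It stores $O(P\lceil\delta\rceil)$ intervals and has two properties.

- **(i)** At any time, it can produce a set $Y_\ell$ of at most $(\ell+2)\delta$ points piercing the current unfinished phase.
- **(ii)** At the end of an epoch, it produces a family $M_\ell$ of at least $(\ell-1)\delta$ disjoint intervals from that epoch.

*Proof.* Let $g=\ell\delta$. Keep a multiset $H$ of intervals, empty at the start of each epoch. Give each point $x$ the weight $p_x=(1+\eta)^{m_x}$, where $m_x$ counts the members of $H$ containing $x$. Let $\Phi=\sum_xp_x$. The weights are represented implicitly by $H$, and exact arithmetic on them needs $O(P\log h)$ bits.

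Call an interval *heavy* if its total weight is at least $\Phi/g$, and *light* otherwise. During a phase, $H$ is fixed and the light intervals are fed to a fresh run of Lemma 7. The phase ends with the arrival that brings this run's solution $J$ to size $\lceil\delta\rceil$. Then $J$ is added to $H$.

(i) For each integer $1\le j\le g$, take the first point at which the cumulative weight reaches $j\Phi/g$. These at most $g$ points pierce every heavy interval. In an unfinished phase the run's solution has size less than $\delta$, so at most $2\delta$ further points pierce the light intervals.

(ii) The members of $J$ are disjoint and light, so adding them multiplies $\Phi$ by at most $1+\eta|J|/g$. At the end of the epoch, let $m=\max_xm_x$. Then
$$(1+\eta)^m\le\Phi\le U e^{\eta|H|/g}.$$
Since $|H|\ge P\delta\ge g\eta^{-2}\ln U$, this gives $m\ln(1+\eta)\le\eta(1+\eta)|H|/g$.

A family of intervals that covers each point at most $m$ times splits into $m$ families of disjoint intervals. Using $\ln(1+\eta)\ge\eta/(1+\eta)$, the largest of them has size at least
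$$\frac{|H|}{m}\ge\frac{g}{(1+\eta)^2}\ge g-\frac gh\ge(\ell-1)\delta .\qquad∎$$

### 5.4 Keeping enough anchors

Run all $h$ levels in parallel, starting from some position $T_0$. From the state at time $t$, define lists of anchors $\mathcal S_\ell(t)$ and $\mathcal A_\ell(t)$ as follows.

- $\mathcal S_1(t)=\{(\emptyset,Y_1,t)\}$.
- For $\ell\ge2$, $\mathcal S_\ell(t)$ consists of $\mathcal A_{\ell-1}(t)$ and the anchor $(M_{\ell-1},Y_\ell,t)$. Here $M_{\ell-1}$ comes from the last completed epoch of level $\ell-1$. If there is no such epoch, this anchor is omitted.
- If item $t+1$ ends a phase of level $\ell$, a copy of $\mathcal S_\ell(t)$ is *archived* with that phase. Archived anchors process item $t+1$ and all later items.
- $\mathcal A_\ell(t)$ consists of $\mathcal S_\ell(t)$ and the archives of the finished level-$\ell$ phases in the current epoch and the last completed epoch. Older archives of level $\ell$ are discarded.

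Each $\mathcal A_\ell$ is a union of at most $2P$ lists of type $\mathcal S_\ell$. By induction, $|\mathcal S_\ell|\le(3P)^{\ell-1}$ and $|\mathcal A_\ell|\le(3P)^\ell$. By Lemma 9, every anchor has slack at most $4\delta$.

**Lemma 10.** At every time $t$ and every level $\ell$:

- **(A)** Every position from the start of the current level-$\ell$ phase up to $t+1$ is served by an anchor in $\mathcal S_\ell(t)$.
- **(B)** Every position from the start of the last completed level-$\ell$ epoch up to $t+1$ is served by an anchor in $\mathcal A_\ell(t)$. If no epoch has been completed, the range starts at $T_0$.

*Proof.* Statement (A) for $\ell=1$ is Lemma 9(i).

Next, (A) for level $\ell$, at all times, implies (B) for level $\ell$. The positions of a finished phase $[a,b]$ are served by its archive $\mathcal S_\ell(b-1)$. The remaining positions are served by $\mathcal S_\ell(t)$.

Finally, (B) for level $\ell-1$ implies (A) for level $\ell$. Let $s$ be a position in the range of (A). If $s$ is also in the range of (B) for level $\ell-1$, then $\mathcal A_{\ell-1}(t)$ serves it. Otherwise level $\ell-1$ has a last completed epoch, and that epoch began after $s$. So $M_{\ell-1}$ arrived during $[s,t]$. By Lemma 9(i), $Y_\ell$ pierces all arrivals in $[s,t]$. Thus $(M_{\ell-1},Y_\ell,t)$ serves $s$. ∎

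We also delete an anchor $(M,Y,t)$ as soon as position $t+1$ has left the window. It can then serve no position of the present or any future window.

Let $s\ge T_0$ be a position of the current window with $\alpha(s,T)<(h-1)\delta$. By Lemma 9(ii), no completed level-$h$ epoch lies inside $[s,T]$. So by Lemma 10(B), some anchor serves $s$. Let $z$ be the optimum among all stored, unexpired intervals. Lemma 8 gives
$$\alpha(s,T)\le\tfrac52z+4\delta. \tag{5}$$

### 5.5 Choosing the scale

Set $h=1+\lceil96/\varepsilon\rceil$ and $\delta_j=2^j/(h-1)$ for $j\ge1$. Let $\alpha_T$ be the optimum of the window at time $T$, and let $z_T$ be the size of our output, with $\alpha_0=z_0=0$. Put $m_T=\max(1,z_{T-1})$.

During step $T$, run one copy of the structure of Section 5.4 for each $j$ with $\delta_j\le m_T$. A copy that fails this condition is erased. It starts afresh when the condition next holds. The output is an optimal selection among all stored, unexpired intervals.

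**Ratio.** We prove $\alpha_T\le(5/2+\varepsilon)z_T$ by induction on $T$. By the induction hypothesis, for every $1\le T'\le T$,
$$\alpha_{T'}\le\alpha_{T'-1}+1\le3z_{T'-1}+1\le4m_{T'}. \tag{6}$$

Choose $j$ with $\alpha_T<2^j\le2\alpha_T$. By (6), $\delta_j\le8m_T/(h-1)\le m_T$, so copy $j$ is running. Let $T_0$ be the step at which it last started, and let $s_0$ be the start of the window.

Suppose $s_0<T_0$. The items in $[s_0,T_0-1]$ all belonged to the window at time $T_0-1$, when copy $j$ was not running. By (6), their optimum is at most $4m_{T_0-1}<4\delta_j$.

In either case, applying (5) with $s=\max(s_0,T_0)$ gives
$$\alpha_T\le\tfrac52z_T+8\delta_j\le\tfrac52z_T+\tfrac{\varepsilon}{6}\alpha_T .$$
For $\varepsilon\le1/2$, this implies $\alpha_T\le(5/2+\varepsilon)z_T$.

**Space.** There are $O(\log(hU))$ running copies, each with $\delta_j\le m_T\le\alpha_T+1$. Each copy has at most $h(3P)^h$ anchors. An anchor uses $O(P\lceil\delta_j\rceil)$ words for $M$ and $Y$. Its gap runs have seen only window items, so together they use $O(\alpha_T)$ words. The total is $\alpha_T(\varepsilon^{-1}\log U)^{O(1/\varepsilon)}$. ∎

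### 5.6 Tightness with short coordinates

The lower bound of $5/2$ is due to Alexandru and Konrad [2]. Since our space depends on $\log U$, we give a version of their reduction with $U=O(L^2)$.

In the three-party chain problem, the first player has $X\in\{0,1\}^n$. The second has $i\in[n]$ and $X'\in\{0,1\}^n$, and the third has $j\in[n]$. They are promised that $X_i=X'_j$. Any one-way protocol that finds this bit with probability $2/3$ has a message of $\Omega(n)$ bits [9].

Let $G=n+2$, $U=(2n+3)G$ and $L=3n+2$. The players insert the intervals below, passing on the algorithm's memory. The second player also passes on $i$. An interval whose associated bit is $0$ is replaced by $[1,U]$.

1. For $a=1,\dots,n$, the first player inserts $[1,aG]$ and $[U-aG,U]$, both associated with $X_a$.
2. For $b=1,\dots,n$, the second player inserts $[iG+b+1,\ U-(i+1)G+b]$, associated with $X'_b$.
3. The third player inserts the one-point intervals at $p=iG+j$ and $q=U-(i+1)G+j+1$, followed by $2(i-1)$ copies of $[1,U]$.

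At the end, exactly the intervals with $a<i$ have expired. Every remaining interval contains $p$ or $q$, except possibly the three with $a=i$ or $b=j$.

If the bit is $0$, the optimum is $2$. If it is $1$, those three intervals together with $\{p\}$ and $\{q\}$ are disjoint, so the optimum is $5$. An algorithm with ratio below $5/2$ outputs at least three intervals exactly when the bit is $1$. It therefore needs $\Omega(L)$ bits.

## 6. What remains open

These results determine the optimal constants for matching, vertex cover and interval selection. They do not determine whether the dependence on $1/\varepsilon$ can be made polynomial. Theorem 3 uses the inner-product structure of coverage functions, so it does not settle the case of general monotone submodular functions studied in [8, 12].
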